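\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Mean convex fill-ins and ground states of the Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
O.~Hijazi and S.~Montiel proved that if a compact $3$-manifold of nonnegative scalar curvature has boundary metric $\gamma$ and mean curvature $H>0$, then the first Dirac eigenvalue of $H^2\gamma$ is at least $\frac12$. We prove that on the $2$-sphere there is no other restriction on $H^2\gamma$. This solves the fill-in problem for Bartnik data on $S^2$ up to conformal equivalence.

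The proof rests on a new property of the Dirac operator. For every metric on $S^2$, the first eigenvalue is simple over the quaternions, its eigenspinors have no zeros, and the surface they represent bounds an immersed ball in $\R^3$. We also solve the problem on the torus, and in higher genus within every conformal class that has a fill-in. The extremal fill-ins are flat handlebodies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with a spectral constraint on the boundary of a manifold with nonnegative scalar curvature. For a metric $h$ on $S^2$, let $\lambda_1(h)$ be the smallest positive eigenvalue of its Dirac operator. Mean curvature is the sum of the principal curvatures for the outward normal, so that $H=2$ for the unit ball in $\R^3$.

\begin{thm}[Hijazi--Montiel \cite{HM}]\label{HMthm}
Let $(\Omega^3,g)$ be compact and oriented, with $R_g\ge0$ and boundary $(S^2,\gamma)$ of mean curvature $H>0$. Then
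\[
\lambda_1(H^2\gamma)\ge\tfrac12,
\]
and equality holds if and only if $\Omega$ carries a nonzero parallel spinor.
\end{thm}

This refines an estimate of Hijazi, Montiel, and X.~Zhang \cite{HMZ}. It is one of several known obstructions in the \emph{fill-in problem}, which asks which Bartnik data $(\Sigma,\gamma,H)$ bound a manifold of nonnegative scalar curvature. Others are the positivity of the Brown--York mass, proved by Y.~Shi and L.-F.~Tam \cite{ST}, and the bounds on total mean curvature in \cite{MM,SWW,Baer,FHH,WW}. Spacetime versions appear in \cite{Raulot,Chow}. In the other direction, fill-ins have been constructed when $H$ is small in a suitable sense \cite{Jauregui,JMT,SWW,EKM}. The necessary conditions and the sufficient conditions meet only for special data.

Theorem~\ref{HMthm} involves the data only through the combination $H^2\gamma$, which also plays a central role in M.~Gromov's comparison theory for mean convex boundaries \cite{Gromov}.

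\begin{defn}
Let $\Sigma$ be a closed connected oriented surface. An \emph{NNSC fill-in} of $\Sigma$ is a compact connected oriented Riemannian $3$-manifold $(\Omega,g)$ with $\partial\Omega=\Sigma$, $R_g\ge0$, and $H>0$. Its \emph{normalized boundary metric} is $H^2\gamma$, where $\gamma$ is the metric induced on $\Sigma$.
\end{defn}

To prescribe $H^2\gamma$ is to prescribe the Bartnik data up to the conformal equivalence $(\gamma,H)\sim(e^{2u}\gamma,e^{-u}H)$. The problem we address is to determine which metrics arise in this way. On the sphere, the answer is the converse of Theorem~\ref{HMthm}.

\begin{thm}\label{main}
A metric $h$ on $S^2$ is the normalized boundary metric of an NNSC fill-in if and only if $\lambda_1(h)\ge\frac12$. Moreover:
\begin{itemize}
\item If $\lambda_1(h)>\frac12$, the fill-in can be taken to be a conformally flat ball of positive scalar curvature.
\item If $\lambda_1(h)=\frac12$, every such fill-in is flat, and its data $(\gamma,H)$ are determined by $h$ up to scaling.
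\end{itemize}
\end{thm}

\begin{rk}
J.~Jauregui \cite{Jauregui} showed that when $\gamma$ has positive curvature, the data $(S^2,\gamma,\kappa H)$ have a threshold value of $\kappa$ at which fill-ins cease to exist. He conjectured that a fill-in exists at the threshold; see \cite{JMT}. Theorem~\ref{main} says that for the normalized problem the threshold is $2\lambda_1(H^2\gamma)$ and is always attained, with no assumption on the curvature. We make no claim about the conjecture for a fixed metric $\gamma$.
\end{rk}

Theorem~\ref{main} follows from an analogue of Weyl's embedding theorem, with mean convexity in place of convexity. Recall that an eigenspinor on $S^2$ determines a conformal map to $\R^3$, its \emph{Weierstrass representation}, which has branch points at the zeros of the spinor \cite{Friedrich,KPP,Taimanov}.

\begin{thm}\label{ground}
Let $h$ be any metric on $S^2$.
\begin{enumerate}
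\item The eigenspace of $\lambda_1(h)$ has complex dimension two.
\item Its nonzero elements vanish nowhere.
\item There is an immersion $\Phi$ of the closed ball $B^3$ into $\R^3$ whose boundary satisfies
\[
H>0,\qquad H^2\gamma=4\lambda_1(h)^2\,h.
\]
The map $\Phi|_{S^2}$ is unique up to similarities of $\R^3$. It is the Weierstrass representation of a first eigenspinor.
\end{enumerate}
\end{thm}

\begin{rk}
Dirac eigenspaces on a surface are quaternionic vector spaces, so two is the least possible dimension. For the Laplacian, statements like (1) and (2) come from the maximum principle, which the Dirac operator lacks. The Pl\"ucker formula of Ferus, Leschke, Pedit, and Pinkall \cite{FLPP} gives (1) when $\lambda_1(h)^2\operatorname{Area}(h)<16\pi$, but this product is unbounded \cite{AJ}. A.~Hermann \cite{Hermann} proved (2) for generic metrics. To our knowledge, none of the three statements was known for all metrics.

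In the language of \cite{KPP}, part (3) says that every positive half-density on the Riemann sphere is a constant multiple of the mean curvature half-density of an unbranched immersion. The closest earlier existence theorem that we know is due to M.~Anderson \cite{Anderson}. It prescribes the conformal class and the function $H$, up to a finite-dimensional correction, and it allows branch points.
\end{rk}

An immersion of $S^2$ is \emph{Alexandrov embedded} if it extends to an immersion of $B^3$.

\begin{cor}\label{contractible}
Consider the space of Alexandrov embedded immersions $S^2\to\R^3$ with $H>0$, modulo similarities, in the smooth topology. The assignment of $H^2\gamma$ is a homeomorphism from this space onto $\{h:\lambda_1(h)=\frac12\}$. In particular, the space is contractible.
\end{cor}

For embedded mean convex spheres, the moduli space was shown to be path-connected by Buzano, Haslhofer, and Hershkovits \cite{BHH}, using mean curvature flow with surgery.

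To treat surfaces of higher genus, we need the following theorem of A.~Carlotto and C.~Li.

\begin{thm}[Carlotto--Li \cite{CL}]\label{CLthm}
Let $\Omega^3$ be compact, connected, and oriented, with connected boundary. Suppose that it admits a metric with $R>0$ and $H>0$. Then $\Omega$ is an interior connected sum $V\#N$, where $V$ is a handlebody and $N$ is a closed manifold admitting positive scalar curvature. The space of metrics on $\Omega$ with $R>0$ and $H>0$, modulo diffeomorphisms, is path-connected.
\end{thm}

By Lemma~\ref{robin} below, this applies to every NNSC fill-in. We call $V$ the \emph{handlebody of $\Omega$}. Up to diffeomorphisms fixing $\Sigma$, it is determined by the kernel of $\pi_1(\Sigma)\to\pi_1(\Omega)$.

\begin{defn}
Let $V$ be a handlebody with a spin structure, and let $h$ be a metric on $\Sigma=\partial V$. Each homomorphism $\sigma:\pi_1(V)\to\SU(2)$ defines a flat bundle $E_\sigma$. We set
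\[
\lambda_V(h)=\min_\sigma\,\min\{|\lambda|:\lambda\text{ is an eigenvalue of the Dirac operator of $h$ twisted by }E_\sigma\}.
\]
\end{defn}

A change of spin structure on $V$ is absorbed by multiplying $\sigma$ by signs. When $V=B^3$ we have $\lambda_V=\lambda_1$.

\begin{thm}\label{handle}
Let $V$ be a handlebody and let $h$ be a metric on $\Sigma=\partial V$. Assume that either
\begin{itemize}
\item $\Sigma$ is a sphere or a torus, or
\item $h$ is conformal to the boundary metric of some NNSC fill-in with handlebody $V$.
\end{itemize}
Then $\lambda_V(h)>0$, and $V$ carries a flat metric with
\[
H>0,\qquad H^2\gamma=4\lambda_V(h)^2\,h.
\]
The first and second fundamental forms of its boundary are unique up to scaling. Furthermore, $h$ is the normalized boundary metric of an NNSC fill-in with handlebody $V$ if and only if $\lambda_V(h)\ge\frac12$.
\end{thm}

In particular, a metric on the torus is a normalized boundary metric exactly when $\lambda_V(h)\ge\frac12$ for some solid torus $V$ bounded by it. In any genus, an NNSC fill-in can be replaced by a flat handlebody whose normalized boundary metric is a constant multiple of the original one, and the constant is at least $1$.

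For genus at least two, we do not determine which conformal classes have a fill-in. Our proof shows that a positive answer to the following question would settle this as well.

\medskip
\noindent\textbf{Question.} For a handlebody $V$ of genus at least two, is the set $\{h:\lambda_V(h)>0\}$ connected?
\medskip

The proofs use the method of continuity. Once the surface defined by a first eigenspinor bounds a flat manifold, the equality case of Theorem~\ref{HMthm} forces the eigenspace to be as small as possible. This gives openness. For closedness, we show that boundaries of flat mean convex manifolds can neither touch themselves from the inside nor develop a branch point. The first fact comes from a version of T.~Frankel's second variation argument \cite{Frankel}. For unbranched surfaces, such a use of the maximum principle is familiar; see for example \cite{LMB}. In positive genus, minimizing over $\sigma$ is what makes the periods of the Weierstrass representation vanish.

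\section{Preliminaries}

\subsection{Ground states}

Fix a handlebody $V$ with a spin structure. Let $\Sigma=\partial V$ and $\Gamma=\pi_1(V)$, which is a free group. Let $\tilde V$ be the universal cover of $V$. Its boundary $\tilde\Sigma$ is a connected covering space of $\Sigma$.

In dimensions two and three, the spinor bundle $S$ has complex rank two. It carries a parallel quaternionic structure that commutes with Clifford multiplication. We write this structure as right multiplication, and we identify $\SU(2)$ with the unit quaternions. The spinor bundle of a $3$-manifold restricts to that of its boundary. We choose the sign in this identification so that parallel spinors satisfy $D_\gamma\varphi=\frac H2\varphi$ on the boundary.

\begin{defn}
For a homomorphism $\sigma:\Gamma\to\SU(2)$, a \emph{$\sigma$-spinor} is a spinor $\psi$ on $\tilde\Sigma$ with $\tau_*\psi=\psi\,\sigma(\tau)$ for all $\tau\in\Gamma$. A \emph{ground state} of $h$ is a $\sigma$-spinor, for some $\sigma$, such that
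\[
D_h\psi=\lambda_V(h)\psi,\qquad \int_\Sigma|\psi|^2\,d\mu_h=1.
\]
\end{defn}

The $\sigma$-spinors are the sections of a real bundle over $\Sigma$ whose complexification is $S\otimes E_\sigma$. The spectrum on this bundle is symmetric, because multiplication by the area form anticommutes with $D_h$. Hence ground states exist. We use the following standard facts.
\begin{itemize}
\item For a positive function $\rho$, we have $D_{\rho^2h}(\rho^{-1/2}\psi)=\rho^{-3/2}D_h\psi$. So $\lambda_V(\kappa^2h)=\lambda_V(h)/\kappa$ for constants $\kappa>0$, and the set
\[
\cU=\{h:\lambda_V(h)>0\}
\]
is a union of conformal classes.
\item The twisted operators form a continuous elliptic family in $(h,\sigma)$, once spinor bundles are identified as in \cite{BG}, and $\sigma$ ranges over a compact set. Hence $\lambda_V$ is continuous in the smooth topology. If $h_i\to h$ and $\psi_i$ are ground states of $h_i$, then along a subsequence $\sigma_i\to\sigma$ and $\psi_i\to\psi$ in $C^\infty_{\rm loc}(\tilde\Sigma)$, where $\psi$ is a ground state of $h$.
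\end{itemize}

Theorem~\ref{HMthm} holds with flat coefficients. The proof is that of \cite{HM}, and we include it in the appendix.

\begin{prop}\label{twisted}
Let $(\Omega,g)$ be an NNSC fill-in with a spin structure, and let $E$ be a flat Hermitian bundle over $\Omega$. Every eigenvalue of the Dirac operator of $H^2\gamma$, twisted by $E$, has absolute value at least $\frac12$. The eigenspinors with eigenvalue $\frac12$ are exactly the sections $H^{-1/2}\varphi|_\Sigma$, where $\varphi$ is a parallel section of $S\otimes E$ over $\Omega$.
\end{prop}

If $\Omega=V\#N$, then the spin structure and the bundles $E_\sigma$ extend from $\Sigma$ to $\Omega$. Therefore
\begin{equation}\label{necessary}
\lambda_V(H^2\gamma)\ge\tfrac12\quad\text{for every NNSC fill-in with handlebody }V.
\end{equation}

A normalized boundary metric can always be scaled down.

\begin{lem}\label{robin}
Let $(\Omega,g)$ be an NNSC fill-in with normalized boundary metric $h$, and let $0<\kappa<1$. Then some metric conformal to $g$ has $R>0$, $H>0$, and normalized boundary metric $\kappa^2h$.
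\end{lem}

\begin{proof}
The problem
\[
-8\Delta u+R_gu=1\ \text{ in }\Omega,\qquad 4\partial_\nu u+(1-\kappa)Hu=0\ \text{ on }\Sigma
\]
is coercive, and its solution is positive by the maximum principle. The metric $u^4g$ has scalar curvature $u^{-5}$, boundary metric $u^4\gamma$, and mean curvature $u^{-2}(H+4\partial_\nu u/u)=\kappa u^{-2}H$.
\end{proof}

\subsection{The Weierstrass representation}

We recall the formulas that we need from \cite{Friedrich,Taimanov}. Write $h=\rho^2|dz|^2$ in a conformal coordinate $z=x+iy$. A spinor $\psi$ is given by two sections $\alpha\sqrt{dz}$, $\beta\sqrt{dz}$ of the square root of the canonical bundle, and
\begin{equation}\label{norms}
|\psi|^2=\rho^{-1}(|\alpha|^2+|\beta|^2),\qquad |D_h\psi|^2\,d\mu_h=4\rho^{-1}(|\alpha_{\bar z}|^2+|\beta_{\bar z}|^2)\,dx\,dy.
\end{equation}
The quaternions $i$ and $j$ act by $(\alpha,\beta)\mapsto(i\alpha,-i\beta)$ and $(\alpha,\beta)\mapsto(\beta,-\alpha)$. The equation $D_h\psi=\lambda\psi$ reads
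\begin{equation}\label{dirac}
2\alpha_{\bar z}=\lambda\rho\bar\beta,\qquad 2\beta_{\bar z}=-\lambda\rho\bar\alpha.
\end{equation}
For a solution with $\lambda>0$, the $\R^3$-valued form
\[
\omega_\psi=2\Re\Big[\big(\tfrac12(\alpha^2-\beta^2),\ \tfrac i2(\alpha^2+\beta^2),\ \alpha\beta\big)\,dz\Big]
\]
is globally defined and closed. It has the following properties.
\begin{enumerate}
\item[(W1)] Where $\psi\ne0$, a local primitive $F$ of $\omega_\psi$ is an immersion with induced metric $|\psi|^4h$. Its mean curvature is $2\lambda/|\psi|^2$ for the unit normal
\[
\nu_\psi=\frac{\big(-2\Re(\alpha\bar\beta),\ 2\Im(\alpha\bar\beta),\ |\alpha|^2-|\beta|^2\big)}{|\alpha|^2+|\beta|^2}.
\]
In particular, $H^2\gamma=4\lambda^2h$.
\item[(W2)] Replacing $\psi$ by $\psi q$, for a unit quaternion $q$, rotates $\omega_\psi$ and $\nu_\psi$. All rotations arise in this way.
\item[(W3)] If $\psi$ is the restriction of a parallel spinor on a domain immersed in $\R^3$, transferred to a conformal boundary metric, then $F$ is the boundary immersion up to a similarity.
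\end{enumerate}

Suppose that a nontrivial solution vanishes at $z=0$. By \eqref{dirac} and unique continuation \cite{HW}, it vanishes to a finite order $m\ge1$, and its leading Taylor polynomial is holomorphic. Thus
\[
(\alpha,\beta)=(\alpha_0,\beta_0)z^m+O(|z|^{m+1}),\qquad(\alpha_0,\beta_0)\ne0.
\]
By (W2) we may assume $\beta_0=0$. After an isometry of $\R^3=\mathbb C\times\R$ and a linear change of $z$, we obtain
\begin{equation}\label{branch}
F(z)=(z^N,0)+O(|z|^{N+1}),\qquad \lim_{z\to0}\nu_\psi(z)=(0,1),\qquad N=2m+1\ge3.
\end{equation}

\begin{lem}\label{periods}
If $h\in\cU$ and $\psi$ is a ground state of $h$, then $\omega_\psi$ is exact on $\tilde\Sigma$. Its primitive $F_\psi:\tilde\Sigma\to\R^3$ is equivariant for a homomorphism $\theta$ from $\Gamma$ to the group of Euclidean motions.
\end{lem}

\begin{proof}
For $V=B^3$ there is nothing to prove. Otherwise, cut $\Sigma$ along a complete system of meridians. We obtain a planar fundamental domain $P\subset\tilde\Sigma$ with boundary curves $m_k$ and $\tau_km_k$, where the $\tau_k$ are free generators of $\Gamma$. The translates of $P$ are glued along a tree, so the translates of the $m_k$ generate $H_1(\tilde\Sigma)$. By (W2), each deck transformation changes $\omega_\psi$ by a rotation. It is therefore enough to show that the period over $\tau_km_k$ vanishes for each $k$.

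Choose $f\in C^\infty(P)$ equal to $1$ near $\tau_km_k$ and to $0$ near the other boundary curves. For $s\in\R$, the spinor $\psi_s=\psi e^{isf}$ on $P$ extends to a $\sigma_s$-spinor, where $\sigma_s$ differs from $\sigma$ only in its value on $\tau_k$. This change is allowed because $\Gamma$ is free. Since $|\psi_s|=|\psi|$, the definition of $\lambda=\lambda_V(h)$ gives
\[
\int_P|D_h\psi_s|^2\,d\mu_h\ge\lambda^2,
\]
with equality at $s=0$. The components of $\psi_s$ are $(e^{isf}\alpha,e^{-isf}\beta)$. Using \eqref{norms} and \eqref{dirac}, we find
\[
0=\frac d{ds}\Big|_{s=0}\int_P|D_h\psi_s|^2\,d\mu_h=8\lambda\int_P\Re(if_{\bar z}\alpha\beta)\,dx\,dy=2\lambda\int_Pdf\wedge\omega_\psi^3.
\]
By Stokes' theorem, the period of the third component $\omega^3_\psi$ vanishes. For every unit quaternion $q$, the spinor $\psi q$ is again a ground state, with $\sigma$ replaced by $q^{-1}\sigma q$. By (W2), the periods of all three components vanish. The equivariance follows from (W2).
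\end{proof}

\begin{defn}
Let $\cF$ be the set of metrics $h$ on $\Sigma$ for which $V$ carries a flat metric with $H>0$ and $H^2\gamma$ a constant multiple of $h$.
\end{defn}

\begin{lem}\label{rigid}
Let $g$ be a flat metric on $V$ with $H>0$ and $H^2\gamma=\kappa^2h$ for a constant $\kappa>0$. Then $\kappa=2\lambda_V(h)$, so that $\cF\subset\cU$. The ground states of $h$ vanish nowhere and are quaternionic multiples of one another. For each ground state $\psi$, the map $F_\psi$ is the restriction to $\tilde\Sigma$ of a developing map $\tilde V\to\R^3$ of a constant multiple of $g$, and $\nu_\psi$ is the outward normal.
\end{lem}

\begin{proof}
Since $\tilde V$ is flat and simply connected, its parallel spinors form a quaternionic line. If $\varphi\ne0$ is one of them, then $\tau_*\varphi=\varphi\,\sigma(\tau)$ for a homomorphism $\sigma:\Gamma\to\SU(2)$. By Proposition~\ref{twisted}, we have $\lambda_V(H^2\gamma)=\frac12$, and every ground state is $H^{-1/2}$ times the restriction of a parallel spinor on $\tilde V$. The claim about $F_\psi$ is (W3). The two normals agree because the mean curvature is positive for both.
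\end{proof}

\section{Limits of flat mean convex manifolds}

This section proves the following theorem, from which all of our results follow.

\begin{thm}\label{clopen}
The set $\cF$ is open and closed in $\cU$.
\end{thm}

The main work is to rule out branch points in a limit. This is a local matter, and we use the following setting in the next two lemmas.

Let $\Omega_i$ be metrically complete flat $3$-manifolds with smooth boundary, and let $\Phi_i:\Omega_i\to\R^3$ be local isometries. Assume that $H\ge c>0$ on all of $\partial\Omega_i$, with $c$ independent of $i$. Let $U$ be a closed disc about $0\in\mathbb C$, smoothly embedded in each $\partial\Omega_i$. Assume that $F_i=\Phi_i|_U$ converges smoothly to a map $F$ such that
\begin{equation}\label{setting}
F(0)=0,\qquad\text{and on $U\setminus\{0\}$ the map $F$ is an immersion and does not vanish.}
\end{equation}
We assume no curvature bound near $0$ or outside $U$.

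The first lemma keeps the rest of the boundary away from the center of $U$.

\begin{lem}\label{separation}
There is $s>0$ such that the following holds for all large $i$. If $x\in U$ and $|F_i(x)|<s$, then every path in $\Omega_i$ that starts at $x$ and has length less than $s$ meets $\partial\Omega_i$ only in $U$.
\end{lem}

\begin{proof}
Choose $\ve>0$ with $|F_i|>2\ve$ on $\partial U$ for large $i$. By \eqref{setting}, for large $i$ the second fundamental forms $A_i$ are uniformly bounded on $\{x\in U:|F_i(x)|\ge\ve/2\}$. Fix a smooth function $\chi_0:\R^3\to[0,1]$ equal to $0$ on $\{|X|\le\ve/2\}$ and to $1$ on $\{|X|\ge\ve\}$. Let $\chi=\eta\chi_0$. Here $\eta\in(0,1)$ is a small constant to be fixed below, and we require $|\nabla\chi|\le\frac12$. Put $s=\min\{\eta,\ve/2\}$.

Suppose that the conclusion fails for some large $i$, and let $d$ be the path metric of $\Omega_i$. Then the function
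\[
d(x,y)+\chi(F_i(x)),\qquad x\in U,\quad y\in\partial\Omega_i\setminus\operatorname{int}U,
\]
has a minimum less than $s$. Let $(x,y)$ attain it. Then $|F_i(x)|<\ve$, and a shortest path from $x$ to $y$ is mapped into $\{|X|<2\ve\}$. This path therefore avoids $\partial U$. In particular, $x\in\operatorname{int}U$ and $y\notin U$.

The path meets $\partial\Omega_i$ only at its endpoints. Indeed, an intermediate boundary point outside $U$ could replace $y$, and one inside $U$ could replace $x$. Either replacement lowers the function, since $|\nabla\chi|\le\frac12$. So the path is a straight segment, and it is orthogonal to the boundary at $y$. It is also transverse to the boundary at $x$. Otherwise, sliding $x$ along the boundary a distance $r$ in the direction of the segment would lower $d(x,y)$ by $r+o(r)$ and raise $\chi$ by at most $r/2+o(r)$.

Choose Euclidean coordinates $(w,t)\in\R^2\times\R$ in which the segment runs up the $t$-axis from $y$ to $x$. Near $y$ the boundary is a graph $t=f_2(w)$ with $\Omega_i$ above it. Near $x$ it is a graph $t=f_1(w)$ with $\Omega_i$ below it. For small $w$, the vertical segment between the graphs lifts to $\Omega_i$ and joins these two pieces of the boundary. Hence
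\[
G(w)=f_1(w)-f_2(w)+\chi(w,f_1(w))
\]
has a local minimum at $w=0$.

We now compute at $w=0$. There $\nabla f_2=0$ and $\Delta f_2=H(y)\ge c$. The equation $\nabla G=0$ reads $(1+\partial_t\chi)\nabla f_1=-\nabla_w\chi$, so $|\nabla f_1|\le2|\nabla\chi|\le1$. With $W^2=1+|\nabla f_1|^2$, the mean curvature formula for a graph gives
\[
\Delta f_1=-WH(x)+W^{-2}\nabla^2f_1(\nabla f_1,\nabla f_1)\le C|A_i(x)|\,|\nabla\chi|^2,
\]
where $C$ is an absolute constant. Since $\frac12\le1+\partial_t\chi\le\frac32$, it follows that
\[
0\le\Delta G\le-c+C\big(|A_i(x)|\,|\nabla\chi|^2+|\nabla^2\chi|\big).
\]
If $\nabla\chi\ne0$ at $F_i(x)$, then $|F_i(x)|\ge\ve/2$, and so $|A_i(x)|$ is uniformly bounded. The right side is therefore at most $-c+C'\eta$, with $C'$ independent of $i$ and $\eta$. Choosing $\eta<c/C'$ gives a contradiction.
\end{proof}

A branch point of the boundary would force the interior to be branched along a curve. The next lemma makes this precise.

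\begin{lem}\label{nobranch}
Suppose also that $F(z)=(z^N,0)+O(|z|^{N+1})$ for an integer $N\ge1$. Let $\nu$ be the limit on $U\setminus\{0\}$ of the outward unit normals $\nu_i$, and suppose that $\nu(z)\to(0,1)$ as $z\to0$. Then $N=1$.
\end{lem}

\begin{proof}
Suppose that $N\ge2$. Write vectors in $\mathbb C\times\R$ as $X=(X',X'')$. Shrink $U$ so that on $U\setminus\{0\}$,
\[
|F'(z)-z^N|\le\tfrac1{10}|z|^N,\qquad|F''(z)|\le\tfrac1{10}|z|^N,\qquad\nu''(z)>\tfrac12.
\]
Let $s$ be given by Lemma~\ref{separation} for this disc. Choose $r>0$ such that the circle $K=\{|z|=r\}$ lies in $U$ and $a=r^N$ satisfies $3a<s$. Fix $i$ so large that Lemma~\ref{separation} applies, that $|F_i-F|\le a/100$ on $U$, and that $\nu_i''>0$ on $U\cap\{|z|\ge r/2\}$. On $K$ we then have
\[
0.89a\le|F_i'|\le1.11a,\qquad|F_i''|\le0.11a.
\]

For $z\in K$, let $\ell_z$ be the path in $\R^3$ that descends vertically from $F_i(z)$ to $(F_i'(z),-a)$ and then runs straight to $(0,-a)$. Its length is less than $3a$. We claim that $\ell_z$ lifts to a path in $\Omega_i$ that starts at $z$ and never returns to the boundary.

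Since $\nu_i''(z)>0$, the lift starts out into the interior. By completeness, it can be continued until it first returns to the boundary, say at $z_*$. Lemma~\ref{separation} gives $z_*\in U$. There are two cases.
\begin{itemize}
\item The return occurs on the vertical part. Then $|F_i'(z_*)|\ge0.89a$, so $|z_*|^N\ge0.8a$ and $|z_*|\ge r/2$. Hence $\nu_i''(z_*)>0$. But a path that reaches the boundary from the interior while descending vertically must arrive at a point where $\nu_i''\le0$.
\item The return occurs on the horizontal part. Then $|F_i'(z_*)|\le1.11a$, so $|z_*|^N\le1.25a$ and $|F_i''(z_*)|\le0.135a$. This contradicts $F_i''(z_*)=-a$.
\end{itemize}
The claim follows.

The endpoint of the lift of $\ell_z$ depends continuously on $z\in K$ and lies in the discrete set $\Phi_i^{-1}(0,-a)$. It is therefore a single point $p$. The plane curve $F_i'|_K$ winds $N\ge2$ times around the origin, so it is not simple. Choose $z_1\ne z_2$ in $K$ with $F_i'(z_1)=F_i'(z_2)$. Traversed backwards, the paths $\ell_{z_1}$ and $\ell_{z_2}$ follow the same horizontal segment and then rise along the same vertical line. By uniqueness of lifts, their lifts from $p$ agree until they first reach the boundary. One of them does so at $z_1$ and the other at $z_2$. Hence $z_1=z_2$, a contradiction.
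\end{proof}

The last ingredient is a standard compactness statement.

\begin{lem}\label{CG}
Let $g_i$ be flat metrics on $V$ with $H\ge c>0$. Suppose that their boundary metrics converge smoothly to a metric $\gamma$, and that their second fundamental forms converge smoothly to a tensor $A$. Suppose also that, for some fixed $r>0$, the inward normal exponential maps embed $\Sigma\times[0,r]$. Then $V$ carries a flat metric with boundary metric $\gamma$ and second fundamental form $A$.
\end{lem}

\begin{proof}
Let $t$ be the $g_i$-distance to $\Sigma$. On the collar, $g_i=dt^2+\gamma_i\big((1-tA_i)\,\cdot\,,(1-tA_i)\,\cdot\,\big)$. After decreasing $r$, these metrics converge smoothly on $\Sigma\times[0,r]$. Every inward normal segment has a focal point within distance $2/c$, so $t\le2/c$ on $V$. The diameters and volumes are therefore uniformly bounded.

Balls of radius $r/8$ centered on $\{t=r/2\}$ have volume bounded below. Each point of $\{t\ge r/2\}$ is joined to that level set by a segment of length at most $2/c$ contained in $\{t\ge r/2\}$. Applying the Bishop--Gromov inequality to a chain of balls along this segment, we get a lower volume bound at every such point. By \cite{CGT}, the injectivity radius is then bounded below on $\{t\ge r/2\}$.

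The Cheeger--Gromov compactness theorem now applies in the interior, and the convergence is explicit on the collar; compare \cite{AKKLT}. A subsequence converges smoothly to a compact flat manifold with boundary $(\Sigma,\gamma)$ and second fundamental form $A$. Comparing it with $(V,g_i)$ for one large $i$ identifies it with $V$, by a diffeomorphism equal to the identity on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{clopen}]
Let $h_i\to h$ in $\cU$. Choose ground states $\psi_i$ of $h_i$. After passing to a subsequence, they converge to a ground state $\psi$ of $h$. Normalize the maps $F_i=F_{\psi_i}$ and $F=F_\psi$ of Lemma~\ref{periods} to vanish at a base point. Then $F_i\to F$ in $C^\infty_{\rm loc}(\tilde\Sigma)$, and the corresponding homomorphisms satisfy $\theta_i\to\theta$.

\medskip
\noindent\underline{Openness.} Suppose that $h\in\cF$. We show that $h_i\in\cF$ for large $i$ along the subsequence, which suffices. We use the Ehresmann--Thurston deformation of a developing map.

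By Lemma~\ref{rigid}, $\psi$ has no zeros, and $F$ extends to a $\theta$-equivariant immersion $\Phi:\tilde V\to\R^3$ with outward normal $\nu_\psi$. Choose a smooth compactly supported function $\zeta\ge0$ on $\tilde V$ with $\sum_{\tau\in\Gamma}\zeta(\tau^{-1}p)=1$, and set
\[
\Psi_i(p)=\sum_{\tau\in\Gamma}\zeta(\tau^{-1}p)\,\theta_i(\tau)\Phi(\tau^{-1}p).
\]
This map is $\theta_i$-equivariant and converges to $\Phi$ in $C^\infty_{\rm loc}$. Let $(x,t)\in\tilde\Sigma\times[0,1)$ be invariant collar coordinates, and let $\xi(t)$ be a compactly supported cutoff with $\xi(0)=1$. Define
\[
\Phi_i(x,t)=\Psi_i(x,t)+\xi(t)\big(F_i(x)-\Psi_i(x,0)\big)
\]
on the collar, and $\Phi_i=\Psi_i$ elsewhere. Then $\Phi_i$ is $\theta_i$-equivariant, restricts to $F_i$, and converges to $\Phi$. Since $V$ is compact, for large $i$ the map $\Phi_i$ is an immersion with outward normal $\nu_{\psi_i}$. The Euclidean metric pulls back to a flat metric on $V$. By (W1), it has $H>0$ and $H^2\gamma=4\lambda_V(h_i)^2h_i$. Thus $h_i\in\cF$.

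\medskip
\noindent\underline{Closedness.} Suppose that $h_i\in\cF$ for all $i$. By Lemma~\ref{rigid}, each $F_i$ extends to a developing map $\Phi_i$ of a flat metric $g_i$ on $V$. Its boundary has metric $|\psi_i|^4h_i$ and mean curvature
\[
H_i=\frac{2\lambda_V(h_i)}{|\psi_i|^2}.
\]
The functions $|\psi_i|$ are uniformly bounded and $\lambda_V(h_i)\to\lambda_V(h)>0$. Hence $H_i\ge c>0$. So Lemmas~\ref{separation} and~\ref{nobranch} can be applied to $\Omega_i=(\tilde V,g_i)$.

If $\psi$ had a zero, then $F$ would have the form \eqref{branch} near it, with $N\ge3$. This is excluded by Lemma~\ref{nobranch}. Therefore $\psi$ has no zeros, $F$ is an immersion, and the first and second fundamental forms of the $g_i$ converge smoothly.

It remains to find a uniform collar. Focal points stay a definite distance from the boundary, because the second fundamental forms are bounded. So if there is no uniform collar, then along a subsequence there are points $x_i\ne y_i$ in $\tilde\Sigma$ whose inward normal segments, of lengths tending to zero, have a common endpoint in $\tilde V$. We allow the segment from $y_i$ to have length zero, which covers a normal segment returning to the boundary. After applying deck transformations, we may assume that $x_i\to p\in\tilde\Sigma$.

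Since $F$ is an immersion, there are a disc $U$ about $p$ and a number $r>0$ such that
\[
(x,t)\mapsto F_i(x)-t\,\nu_{\psi_i}(x)
\]
is injective on $U\times[0,r]$ for all large $i$. Lemma~\ref{separation}, applied to $F-F(p)$ on $U$, shows that $y_i\in U$ for large $i$. This contradicts the injectivity.

Lemma~\ref{CG} now gives a flat metric on $V$ with boundary metric $|\psi|^4h$ and mean curvature $2\lambda_V(h)/|\psi|^2$. Thus $h\in\cF$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{handle}]
We first show that $h\in\cF$. A conformal class is connected, and it is either contained in $\cU$ or disjoint from it. By Theorem~\ref{clopen}, a conformal class that meets $\cF$ is contained in $\cF$.

\smallskip
\noindent\underline{The sphere.} There are no harmonic spinors on $S^2$, because the square root of the canonical bundle has negative degree. So $\cU$ is the set of all metrics, which is convex. The round metric lies in $\cF$. By Theorem~\ref{clopen}, every metric does.

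\smallskip
\noindent\underline{The torus.} The metric $h$ is conformal to a flat metric $\R^2/\Lambda$. Choose a basis $m,l$ of $\Lambda$ such that $m$ represents the meridian of $V$. The cylinder $\R^2/\mathbb Zm$ is the boundary of a round solid cylinder in $\R^3$, and translation by $l$ extends to a screw motion. The quotient is a flat solid torus with constant $H>0$. The identification of its boundary with $\Sigma$ matches the meridians, so it extends to a diffeomorphism with $V$. Thus the conformal class of $h$ meets $\cF$, and $h\in\cF$.

\smallskip
\noindent\underline{The second hypothesis.} Let $\Omega=V\#N$ be the given fill-in, decomposed as in Theorem~\ref{CLthm}. Let $\mathcal M$ be the space of metrics on $\Omega$ with $R>0$ and $H>0$. By \eqref{necessary}, the normalized boundary metric defines a continuous map $\mathcal M\to\cU$. Let $\mathcal M_0$ be the preimage of $\cF$. It is open and closed by Theorem~\ref{clopen}.

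The set $\mathcal M_0$ is invariant under diffeomorphisms of $\Omega$. Indeed, the restriction of such a diffeomorphism to $\Sigma$ preserves the kernel of $\pi_1(\Sigma)\to\pi_1(V)$, so it extends over $V$ and preserves $\cF$.

The set $\mathcal M_0$ is also nonempty. To see this, embed $V$ in $\R^3$ with $H>0$, which is possible by \cite{LM}. Apply Lemma~\ref{robin} to make the scalar curvature positive. Then take a Gromov--Lawson connected sum \cite{GL} with $N$ at an interior point. These steps change the normalized boundary metric only by a constant factor.

Theorem~\ref{CLthm} now gives $\mathcal M_0=\mathcal M$. By Lemma~\ref{robin}, the given metric on $\Omega$ is conformal to a member of $\mathcal M$. So the conformal class of $h$ meets $\cF$, and $h\in\cF$.

\smallskip
In all cases, Lemma~\ref{rigid} shows that $\lambda_V(h)>0$ and that the flat metric has $H^2\gamma=4\lambda_V(h)^2h$. It also shows that the boundary of any such flat metric develops to $F_\psi$ up to a similarity. This gives the uniqueness of the two fundamental forms.

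Finally, the condition $\lambda_V(h)\ge\frac12$ is necessary for a fill-in by \eqref{necessary}. If $\lambda_V(h)=\frac12$, the flat metric is itself a fill-in with normalized boundary metric $h$. If $\lambda_V(h)>\frac12$, apply Lemma~\ref{robin} to the flat metric with $\kappa=1/(2\lambda_V(h))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ground}]
Take $V=B^3$. Then $\Gamma$ is trivial, and the ground states are the first eigenspinors of unit $L^2$ norm. We have just shown that $h\in\cF$. By Lemma~\ref{rigid}, the first eigenspace is a quaternionic line whose nonzero elements vanish nowhere. This proves (1) and (2).

For (3), take $\Phi$ to be a developing map of the flat metric. Any other immersion as in (3) also induces a flat metric on $B^3$. By Lemma~\ref{rigid}, its restriction to $S^2$ is similar to $F_\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The necessity of $\lambda_1(h)\ge\frac12$ is Theorem~\ref{HMthm}. The sufficiency is Theorem~\ref{handle} for $V=B^3$. When $\lambda_1(h)>\frac12$, the fill-in constructed there is conformally flat and has $R>0$.

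Suppose that $\lambda_1(h)=\frac12$, and let $(\Omega,g)$ be any NNSC fill-in with $H^2\gamma=h$. By Proposition~\ref{twisted}, a first eigenspinor $\psi$ equals $H^{-1/2}\varphi|_{S^2}$ for a parallel spinor $\varphi$. Hence $g$ is Ricci-flat, and therefore flat. Since $|\varphi|$ is constant, $H$ is a constant multiple of $|\psi|^{-2}$. This determines $H$ and $\gamma=H^{-2}h$ up to scaling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{contractible}]
The map is continuous, and by Lemma~\ref{rigid} it takes values in $\{h:\lambda_1(h)=\frac12\}$. It is a bijection onto this set by Theorem~\ref{ground}(3). If $h_i\to h$, then every subsequence of the ground states of $h_i$ has a further subsequence converging to a ground state of $h$. The corresponding immersions converge, and the similarity class of the limit depends only on $h$. So the inverse is continuous.

The map $h\mapsto4\lambda_1(h)^2h$ retracts the convex set of all metrics onto $\{h:\lambda_1(h)=\frac12\}$. This set is therefore contractible.
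\end{proof}

\appendix

\section{The Hijazi--Montiel inequality with flat coefficients}

We follow \cite{HM}. Since $E$ is flat, it adds no curvature term.

\begin{proof}[Proof of Proposition~\ref{twisted}]
Let $D$ be the twisted Dirac operator of $\Omega$, and let $D_\gamma$ be that of the boundary. For sections $\varphi$ of $S\otimes E$, the spinorial Reilly formula \cite{HMZ} states that
\begin{equation}\label{reilly}
\int_\Sigma\Big(\langle D_\gamma\varphi,\varphi\rangle-\frac H2|\varphi|^2\Big)=\int_\Omega\Big(|\nabla\varphi|^2+\frac{R_g}4|\varphi|^2-|D\varphi|^2\Big).
\end{equation}
On $\Sigma$, write $\varphi=\varphi_++\varphi_-$ according to the two eigenspaces of Clifford multiplication by $i\nu$. The operator $D_\gamma$ interchanges them. Prescribing either $\varphi_+$ or $\varphi_-$ is an elliptic boundary condition for $D$, and the two conditions are adjoint \cite{HMR}. By \eqref{reilly} and $H>0$, both homogeneous problems have only the zero solution. So $D\varphi=0$ has a unique smooth solution with either component prescribed.

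By conformal covariance, the eigenspinors of $H^2\gamma$ with eigenvalue $\lambda$ are the sections $H^{-1/2}\psi$ with
\[
D_\gamma\psi=\lambda H\psi.
\]
Let $\psi\ne0$ be a solution. Interchanging the labels $\pm$ if necessary, assume that $\int_\Sigma H|\psi_-|^2\le\int_\Sigma H|\psi_+|^2$. Solve $D\varphi=0$ with $\varphi_+=\psi_+$. Then
\[
\int_\Sigma\langle D_\gamma\varphi,\varphi\rangle=2\Re\int_\Sigma\langle D_\gamma\psi_+,\varphi_-\rangle=2\lambda\Re\int_\Sigma H\langle\psi_-,\varphi_-\rangle.
\]
Substituting into \eqref{reilly} and completing the square, we get
\begin{align*}
\int_\Omega\Big(|\nabla\varphi|^2+\frac{R_g}4|\varphi|^2\Big)+\frac12\int_\Sigma H|\varphi_--2\lambda\psi_-|^2
&=2\lambda^2\int_\Sigma H|\psi_-|^2-\frac12\int_\Sigma H|\psi_+|^2\\
&\le\Big(2\lambda^2-\frac12\Big)\int_\Sigma H|\psi_+|^2.
\end{align*}
Hence $|\lambda|\ge\frac12$. If $\lambda=\frac12$, then $\varphi$ is parallel and $\varphi|_\Sigma=\psi$. Conversely, the restriction of a parallel section satisfies $D_\gamma\varphi=\frac H2\varphi$.
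\end{proof}

\end{document}
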